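# Linear equations over nilpotent groups, and the order of mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let a finitely generated virtually nilpotent group act by automorphisms on a compact abelian group. We prove for each $r$ that the action is $r$-mixing as soon as all its restrictions to abelian subgroups are $r$-mixing. Thus the order of mixing is determined by the non-mixing sets, as Masser proved for $\mathbf Z^d$. The statement is false for polycyclic groups. We also show that Ledrappier's example, when placed on the Heisenberg group, keeps its zero entropy but becomes mixing of all orders.*

`2020 MSC codes.` 37A25, 37A15, 11D72, 20C07, 22D40.

**1. Introduction.** In 1978 Ledrappier [Le] found a mixing action of $\mathbf Z^2$ which is not 3-mixing. The failure comes from the identities
$$(1+x+y)^{2^e}=1+x^{2^e}+y^{2^e}\qquad(e=0,1,2,\dots)\tag{1.1}$$
in characteristic 2, and so it is visible on the dilates of a single triangle. Schmidt conjectured that, for actions of $\mathbf Z^d$ by automorphisms of compact abelian groups, every failure of $r$-mixing is similarly visible on the dilates of a single set of $r$ points. In 2004 Masser [Ma] proved this by solving linear equations over multiplicative groups in positive characteristic.

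In this paper we settle the corresponding problem for nilpotent groups. The unknowns in the linear equations then no longer commute, and there is no Frobenius map on the group ring.

We first recall the definitions. An *algebraic action* of a countable group $\Gamma$ is an action by continuous automorphisms on a compact metrizable abelian group $X$, with Haar measure $\mu$. For $r\ge2$ it is *$r$-mixing* if for all Borel sets $B_1,\dots,B_r$ we have
$$\mu(\gamma_1B_1\cap\dots\cap\gamma_rB_r)\longrightarrow\mu(B_1)\cdots\mu(B_r)\tag{1.2}$$
whenever all the $\gamma_i^{-1}\gamma_j$ $(i\ne j)$ leave every finite subset of $\Gamma$. A set of $r$ different elements $g_1,\dots,g_r$ in a free abelian subgroup is *mixing* if (1.2) holds for $\gamma_i=g_i^k$ as $k\to\infty$.

**Theorem A** (Masser [Ma]). *An algebraic action of $\mathbf Z^d$ is $r$-mixing if and only if every subset of $\mathbf Z^d$ of cardinality $r$ is mixing.*

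Here is our main result.

**Theorem 1.** *Let $\Gamma$ be a finitely generated virtually nilpotent group, and let $r\ge2$. For an algebraic action of $\Gamma$ the following are equivalent.*

*(a) The action is $r$-mixing.*

*(b) Its restriction to every free abelian subgroup is $r$-mixing.*

*(c) Every set of cardinality $r$ contained in a free abelian subgroup is mixing.*

The point is that $r$ is the same throughout. If $r$ elements, commuting or not, can move apart and remain correlated, then so can $r$ commuting ones.

Usually finitely many subgroups suffice. The dual group $M$ of $X$ is a left module over $\mathbf Z\Gamma$. Write $\ell_\Gamma(M)$ for the least $r$ such that the action is not $r$-mixing, with $\ell_\Gamma(M)=\infty$ if there is none.

**Theorem 2.** *Let $\Gamma$ be as in Theorem 1, and let $M\ne0$ be a finitely generated $\mathbf Z\Gamma$-module. Then there are finitely many free abelian subgroups $A_j$ of $\Gamma$ and prime ideals $\mathfrak p_j$ of $\mathbf ZA_j$ such that $\mathbf ZA_j/\mathfrak p_j$ embeds in $M$ as a $\mathbf ZA_j$-module and*
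$$\ell_\Gamma(M)=\min_j\ \ell_{A_j}(\mathbf ZA_j/\mathfrak p_j).$$

The terms on the right belong to the commutative theory of [KS], [Sc] and [Ma]. Our proof does not supply an algorithm for finding the $A_j$ and $\mathfrak p_j$.

Two consequences concern mixing of all orders. Schmidt and Ward [SW] proved that a mixing algebraic action of $\mathbf Z^d$ on a connected group is mixing of all orders, and Theorem 1 extends this at once to our $\Gamma$. In the opposite situation we get the following.

**Corollary.** *Let $\Gamma$ be as in Theorem 1, and suppose that $pM=0$ for a prime $p$. Then the action is mixing of all orders if and only if $M$ is torsion-free over $\mathbf F_pA$ for every free abelian subgroup $A$.*

For $\mathbf Z^d$ acting on a totally disconnected group, mixing of all orders is equivalent to completely positive entropy (see [Sc], section 27). This does not extend to nilpotent groups.

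**Theorem 3.** *Let $\Gamma$ be the discrete Heisenberg group, generated by $x,y$ and a central $z$ with $yx=zxy$. Then the shift action of $\Gamma$ on the group of all $\xi:\Gamma\to\mathbf F_2$ with*
$$\xi(g)+\xi(gx)+\xi(gy)=0\qquad(g\in\Gamma)$$
*has zero entropy and is mixing of all orders.*

Let us mention some earlier work on non-commutative groups. Lind and Schmidt [LS] (section 4) discuss ordinary mixing for algebraic actions of the Heisenberg group. Mixing means that non-zero elements of $M$ have finite stabilizers, so the case $r=2$ of Theorem 1 is immediate. Bergelson and Gorodnik [BG] treat higher order mixing for non-commuting epimorphisms of finite-dimensional connected groups. For the real Heisenberg group, Ryzhikov used commutators to pass from mixing to multiple mixing (see [Da]). We know of no earlier result determining a finite order of mixing for general algebraic actions of a non-abelian torsion-free nilpotent group.

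Our proof is a descent on the Hirsch length. A module either resembles one induced from a smaller subgroup, or it does not. This alternative goes back to Hall [H2], and was developed by Brookes and Brown [BB] and by Brookes [Br]. From them we borrow the comparison of a uniform module with its conjugates, and from [Br] the word "impervious". In the first case we descend by taking leading coefficients, somewhat as in Bieri and Strebel [BS]. In the second case we show that every equation comes from the centre. For otherwise the module would resemble its own twist by a transcendental character, and a valuation rules this out.

The paper is arranged as follows. In section 2 we translate mixing into linear equations over an ultrapower, and in section 3 we collect what we need about modules. Section 4 contains the descent step. Twists are treated in section 5, and the reduction to the centre in section 6. Theorems 1 and 2 are proved in section 7, and Theorem 3 in section 8. Finally in section 9 we show that "nilpotent" cannot be replaced by "polycyclic".

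**2. Relations.** Fix a non-principal ultrafilter on the positive integers. For any structure $S$ write $S^\omega$ for the ultrapower, which contains $S$ as the constant sequences.

Let $R$ be a commutative ring, $\Gamma$ a countable group and $M$ an $R\Gamma$-module. By a *relation of length $s\ge1$* we mean an equation
$$\gamma_1m_1+\dots+\gamma_sm_s=0\tag{2.1}$$
in $M^\omega$, where $m_1,\dots,m_s$ are non-zero elements of $M$, and $\gamma_1,\dots,\gamma_s$ are elements of $\Gamma^\omega$ whose cosets $\gamma_1\Gamma,\dots,\gamma_s\Gamma$ are different. Let $\ell_\Gamma(M)$ be the least length of a relation, or $\infty$ if there is none. Clearly $\ell_\Gamma(M)\ge2$. This agrees with the notation of section 1, by the following standard remark.

**Lemma 2.1.** *An algebraic action with dual module $M$ is $r$-mixing if and only if there is no relation of length at most $r$.*

*Proof.* We may suppose that $\Gamma$ is infinite. By approximation, (1.2) can be tested on characters in place of indicator functions. So it fails exactly when there are $m_1,\dots,m_r$, not all zero, and sequences $\gamma_i(n)$, with all $\gamma_i(n)^{-1}\gamma_j(n)$ $(i\neq j)$ leaving every finite set, such that $\sum\gamma_i(n)m_i=0$ for all $n$. Omitting the zero $m_i$ gives a relation.

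Conversely, an element of $\Gamma^\omega$ outside $\Gamma$ avoids any given finite set at almost all indices. So from (2.1) we get such sequences by passing to a subsequence. If $s<r$ we add terms with $m_i=0$. ∎

We will use the following properties without further comment.

If $M'$ is a submodule of $M$ then $\ell_\Gamma(M)\le\ell_\Gamma(M')$. For a direct sum, $\ell_\Gamma$ is the minimum over the summands, as one sees by projecting (2.1) and omitting zero terms. Also $\ell_\Gamma(R\Gamma)=\infty$, because the terms of (2.1) would have disjoint supports.

If $N$ is a subgroup of $\Gamma$ then $N^\omega\cap\Gamma=N$, and so
$$\ell_\Gamma(M)\le\ell_N(M).\tag{2.2}$$
There is equality if $N$ has finite index. For then $\gamma_i=\nu_ig_i$ with $\nu_i$ in $N^\omega$ and $g_i$ in $\Gamma$, and (2.1) reads $\sum\nu_i(g_im_i)=0$.

**3. Modules.** From now until the end of section 6, $\Gamma$ is finitely generated, torsion-free and nilpotent, with centre $Z$. We recall (see [Se], Chapter 1) that $\Gamma/Z$ is also torsion-free, that roots in such groups are unique when they exist, and that every subgroup of infinite index lies in a normal subgroup $N$ with $\Gamma/N\cong\mathbf Z$. We call such an $N$ a *hyperplane*.

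The ring $R$ will be commutative and Noetherian. Then $R\Gamma$ is Noetherian by Hall [H1].

A submodule is *essential* if it meets every non-zero submodule non-trivially. A non-zero module is *uniform* if all its non-zero submodules are essential. We say that two modules are *related* if they have isomorphic non-zero submodules.

**Lemma 3.1.** *A non-zero submodule of a direct sum is related to one of the summands. A sum of pairwise unrelated submodules of any module is direct.*

*Proof.* In the first assertion, take a non-zero element with as few non-zero coordinates as possible. The projection to one of these coordinates is injective on the submodule which it generates. The second assertion follows for finite sums by induction, and hence in general. ∎

We call an $R\Gamma$-module *impervious* if it is not related to any module induced from a hyperplane. By transitivity of induction it is then not related to any module induced from a subgroup of infinite index. The property passes to submodules and to essential extensions, and by Lemma 3.1 also to direct sums.

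We need a notion of rank. Every Noetherian module has a Krull dimension, which is an ordinal if the module is non-zero (see [MR], Chapter 6). Fix an ordinal $\alpha$. For a Noetherian module $U$ of dimension at most $\alpha$, let $\operatorname{rk}U$ be the greatest number of factors of dimension $\alpha$ in a chain of submodules of $U$. This is the length of $U$ modulo the modules of dimension less than $\alpha$. It is finite and additive in exact sequences, it depends only on the lattice of submodules, and it is positive exactly when $U$ has dimension $\alpha$. Every non-zero Noetherian module contains a critical submodule, and this has rank 1 with respect to its own dimension.

Let $K$ be a field and $N$ a hyperplane. We call a non-zero $K\Gamma$-module *thin over $N$* if all its non-zero finitely generated $KN$-submodules have the same dimension $\alpha$, and their ranks are bounded.

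**Lemma 3.2.** *An impervious $K\Gamma$-module $V$ has an essential submodule which is a direct sum of modules thin over $N$.*

*Proof.* By Zorn's Lemma it suffices to find a thin submodule in each non-zero submodule $V'$. Let $\alpha$ be the least dimension of a non-zero finitely generated $KN$-submodule of $V'$, and choose such a submodule $U$ of rank 1. Let $x$ generate $\Gamma$ modulo $N$, and put
$$P=\sum_{j\in\mathbf Z}x^jU,\qquad U_n=U+xU+\dots+x^{n-1}U.$$
Every non-zero finitely generated $KN$-submodule of $P$ has dimension $\alpha$.

The sum defining $P$ is not direct, since $P$ is not induced from $N$. So for some $n$ the map from $U\oplus\dots\oplus x^{n-1}U$ onto $U_n$ has a non-zero kernel. By Lemma 3.1 this kernel has positive rank, and so $\operatorname{rk}U_n<n$. Therefore $\operatorname{rk}(U_{l+1}/U_l)=0$ for some $l$. For $n\ge l$ the module $U_{n+1}/U_n$ is a quotient of $x^{n-l}U_{l+1}/x^{n-l}U_l$, so it too has rank 0. Thus the ranks of the $U_n$ are bounded. Every finitely generated $KN$-submodule of $P$ lies in some $x^jU_n$, and so $P$ is thin. ∎

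**4. Leading coefficients.** The next result is our descent step.

**Lemma 4.1.** *Let $M$ be a uniform $R\Gamma$-module which is not impervious. Then there are a hyperplane $N$ and a uniform $RN$-module $E$ such that*

*(a) every non-zero $R\Gamma$-submodule of $M$ is related to $E$ as an $RN$-module,*

*(b) $\ell_N(E)\le\ell_\Gamma(M)$.*

*Proof.* Some non-zero cyclic submodule $M_0$ of $M$ embeds in a module $\bigoplus_jx^jU$ induced from a hyperplane $N$. Here $x$ generates $\Gamma$ modulo $N$, and we can take $U$ finitely generated over $RN$. The injective hull of $U$ is a finite direct sum of uniform injective $RN$-modules. As $M_0$ is uniform, one of the corresponding projections is injective on $M_0$. So we may suppose that
$$M_0\subseteq\bigoplus_{j\in\mathbf Z}x^jE\tag{4.1}$$
with $E$ uniform and injective.

A non-zero submodule of $M$ meets $M_0$. By Lemma 3.1 it is therefore related over $RN$ to some $x^jE$. Translating by $x^{-j}$ gives (a).

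For (b), take a relation (2.1). Let $M_1$ be the $R\Gamma$-module generated by $M_0$ and $m_1,\dots,m_s$. Let $\varphi:M_0\to E$ be the coordinate with $j=0$ in (4.1). It is $RN$-linear, and for each $m$ in $M_0$ we have
$$\varphi(x^jm)=0\quad\text{for all sufficiently large }j.\tag{4.2}$$

We first extend $\varphi$ to $M_1$ without losing (4.2). The ring $S$ generated by $RN$ and $x$ is a skew polynomial ring, so it is Noetherian. Let $L$ be the $S$-module generated by a finite set of generators of $M_1$. Then $xL\subseteq L$ and $M_1=\bigcup_jx^{-j}L$. Since $L\cap M_0$ is finitely generated over $S$, (4.2) shows that for some $c$ the map $\varphi$ vanishes on
$$x^c(L\cap M_0)=x^cL\cap M_0.$$
As $E$ is injective, $\varphi$ extends to an $RN$-linear map on $M_1$ which vanishes on $x^cL$. Now (4.2) holds for all $m$ in $M_1$.

The $m$ with $\varphi(x^jm)=0$ for all $j$ form an $R\Gamma$-submodule of $M_1$. It meets $M_0$ trivially by (4.1), so it is zero. Hence for each $i$ there is a largest $d_i$ with $\varphi(x^{d_i}m_i)\ne0$. We replace $m_i$ by $x^{d_i}m_i$ and $\gamma_i$ by $\gamma_ix^{-d_i}$, so that all $d_i=0$.

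Write $\gamma_i=\nu_ix^{e_i}$ with $\nu_i$ in $N^\omega$ and $e_i$ in $\mathbf Z^\omega$. After multiplying (2.1) on the left by a suitable element, we can assume that the least $e_i$ is 0. Applying $\varphi$ now removes all the terms with $e_i>0$, and leaves
$$\sum_{e_i=0}\nu_i\varphi(m_i)=0.$$
Here the $\varphi(m_i)$ are non-zero, and the $\nu_i=\gamma_i$ lie in different cosets of $N$. This is a relation for $E$ of length at most $s$. ∎

**5. Twists.** Let $K$ be an algebraically closed field and $V$ a $K\Gamma$-module. For a field $F$ containing $K$ write $V_F=F\otimes_KV$. For a homomorphism $\chi:\Gamma\to F^*$ let $V_F^\chi$ be the same space, with $g$ acting as $\chi(g)g$. It has the same $F\Gamma$-submodules as $V_F$.

**Lemma 5.1.** *Suppose that $V$ is impervious and that some value of $\chi$ is not in $K$. Then the $F\Gamma$-modules $V_F$ and $V_F^\chi$ are unrelated.*

*Proof.* Suppose on the contrary that some non-zero $F\Gamma$-module $Y$ embeds in both. We can take $Y$ cyclic. The two images of a generator, together with the values of $\chi$, are defined over a finitely generated extension of $K$. So we may assume that $F$ is such an extension.

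Take a transcendence basis $\tau_1,\dots,\tau_n$ of $F$ over $K$, with $\tau_1$ a value of $\chi$. As $K((T))$ has infinite transcendence degree, we can embed $K(\tau_1,\dots,\tau_n)$ in it with $\tau_1$ going to $T$. Extending the resulting valuation to $F$, we get a discrete valuation $v$, trivial on $K$, with residue field $K$ and $v(\tau_1)\neq0$. Let $O$ be its ring and $\pi$ a uniformizer, with $v(\pi)=1$.

The kernel $N$ of $v\circ\chi$ is a hyperplane. Let $x$ generate $\Gamma$ modulo $N$, so that $c=v(\chi(x))\ne0$.

We apply Lemma 3.2 with this $N$. The essential submodule remains essential after tensoring with $F$, because over $K\Gamma$ this merely forms a direct sum of copies. So by Lemma 3.1 we can shrink $Y$ to obtain embeddings
$$Y\to P_F,\qquad Y\to Q_F^\chi$$
with $P$ and $Q$ thin over $N$. We take all ranks with respect to the larger of the two dimensions belonging to $P$ and $Q$.

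Let $\Lambda_1,\Lambda_2$ be the inverse images in $Y$ of $O\otimes P$ and $O\otimes Q$. These are $ON$-modules, and
$$x\Lambda_1=\Lambda_1,\qquad x\Lambda_2=\pi^c\Lambda_2.\tag{5.1}$$
The $KN$-module $\Lambda_1/\pi\Lambda_1$ embeds in $P$. Similarly $\Lambda_2/\pi\Lambda_2$ embeds in the twist of $Q$ by a character from $N$ to $K^*$, and such a twist does not change ranks.

Let $U$ be a non-zero finitely generated $FN$-submodule of $Y$, and put $L_i=U\cap\Lambda_i$. The image of $U$ in $P_F$ lies in $F\otimes P'$ for a finitely generated $KN$-submodule $P'$ of $P$. So $L_1$ embeds in $O\otimes P'$ and is finitely generated over $ON$. The same goes for $L_2$. Since both span $U$, each contains a multiple of the other by a power of $\pi$.

For $j$ in $\mathbf Z$ define
$$\mathcal F^j(U)=\text{the image of }L_1\cap\pi^jL_2\text{ in }\Lambda_1/\pi\Lambda_1,$$
$$\mathcal G^j(U)=\text{the image of }L_2\cap\pi^jL_1\text{ in }\Lambda_2/\pi\Lambda_2.$$
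These are finite decreasing filtrations of the non-zero modules $L_1/\pi L_1$ and $L_2/\pi L_2$. The quotients $\mathcal F^j/\mathcal F^{j+1}$ and $\mathcal G^{-j}/\mathcal G^{1-j}$ are isomorphic, because both are isomorphic to
$$\frac{L_1\cap\pi^jL_2}{(\pi L_1\cap\pi^jL_2)+(L_1\cap\pi^{j+1}L_2)}.$$
It follows that $L_1/\pi L_1$ and $L_2/\pi L_2$ have the same rank $\rho(U)$, and that
$$\operatorname{rk}\mathcal F^j(U)+\operatorname{rk}\mathcal G^{1-j}(U)=\rho(U)\qquad(j\in\mathbf Z).\tag{5.2}$$
By thinness $\rho(U)$ is positive and bounded independently of $U$.

Now choose $U$ with $\rho(U)$ maximal. If $U$ is enlarged, then neither term on the left of (5.2) can decrease, so both stay the same. By (5.1) we have $\rho(xU)=\rho(U)$, so this applies also to $xU$. Comparing each of them with $U+xU$, we find that
$$\operatorname{rk}\mathcal F^j(U)=\operatorname{rk}\mathcal F^j(xU).$$
On the other hand (5.1) gives $\mathcal F^j(xU)=x\mathcal F^{j-c}(U)$. Therefore $\operatorname{rk}\mathcal F^j(U)$ has period $c$ as a function of $j$. But it is 0 for large positive $j$, and $\rho(U)>0$ for large negative $j$. This contradiction proves the lemma. ∎

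**6. A proposition.** We can now show that for impervious modules the non-central unknowns are essentially bounded. We keep $K$ algebraically closed, and we put $\Omega=K^\omega$. Elements of $V$ linearly independent over $K$ remain so in $V^\omega$ over $\Omega$. Thus we may regard $V_\Omega$ as a subspace of $V^\omega$.

**Proposition.** *Let $V$ be an impervious $K\Gamma$-module on which $Z$ acts by scalars, through an injective homomorphism from $Z$ to $K^*$. Then the subspaces $\gamma V_\Omega$ of $V^\omega$, taken over the different cosets $\gamma\,\Gamma Z^\omega$ in $\Gamma^\omega$, have a direct sum.*

*Proof.* Identify $Z$ with a subgroup of $K^*$. Then $C=Z^\omega$ is the centre of $\Gamma^\omega$, and it acts on $V^\omega$ as a subgroup of $\Omega^*$ with $C\cap K=Z$. Put $H_0=\Gamma C$ and $W_0=V_\Omega$, so that $W_0$ is an $\Omega H_0$-module. Over $K\Gamma$ it is a direct sum of copies of $V$, so it is impervious.

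Uniqueness of roots in $\Gamma/Z$ gives
$$h\in\Gamma^\omega,\quad n\ge1,\quad h^n\in H_0\quad\Longrightarrow\quad h\in H_0.\tag{6.1}$$

It suffices to treat the cosets lying in a group $H$ generated by $H_0$ and finitely many further elements. Now $H/C$ is finitely generated, torsion-free and nilpotent. By (6.1) the subgroup $H_0/C$ is either everything or of infinite index, and in the latter case it lies in a hyperplane. Repeating this we get a chain
$$H_0\subset H_1\subset\dots\subset H_t=H$$
in which each group is normal in the next, with infinite cyclic quotient. Let $x_j$ generate $H_{j+1}$ modulo $H_j$, and put
$$W_j=\sum_{h\in H_j/H_0}hW_0,\qquad\text{so that}\qquad W_{j+1}=\sum_{i\in\mathbf Z}x_j^iW_j.\tag{6.2}$$

We prove two assertions by induction on $j$:

(i) the sum defining $W_j$ is direct;

(ii) every non-zero $\Omega H_j$-submodule of $W_j$ is related to $W_0$ over $\Omega\Gamma$.

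They are trivial for $j=0$. Assume them for $j$.

We claim that the $\Omega H_j$-modules $x_j^iW_j$ are pairwise unrelated. Granting this, Lemma 3.1 shows that the second sum in (6.2) is direct, which gives (i) for $j+1$. It also shows that a non-zero $\Omega H_{j+1}$-submodule of $W_{j+1}$ is related over $\Omega H_j$ to some $x_j^iW_j$, and so after translation to $W_j$. This gives (ii) for $j+1$.

Suppose then that the claim is false. After a translation, $W_j$ is related to $\delta W_j$ for some $\delta=x_j^i$ with $i\ne0$. By (i) and (ii), $W_0$ is related over $\Omega\Gamma$ to
$$\delta W_j=\bigoplus_{h\in\delta H_j/H_0}hW_0.$$
The group $\Gamma$ permutes these summands. The sum over the orbit of $hW_0$ is induced from the stabilizer $\Gamma\cap hH_0h^{-1}$. By Lemma 3.1, $W_0$ is related to one such sum. Because $W_0$ is impervious, the corresponding stabilizer has finite index in $\Gamma$, and by (6.1) it is then all of $\Gamma$. Thus we have found $h$ outside $H_0$ such that $h^{-1}\Gamma h\subseteq H_0$ and $W_0$ is related to $hW_0$.

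Let $g_1,\dots,g_b$ generate $\Gamma$. There are $g'_l$ in $\Gamma$ with $h^{-1}g_lh\in g'_lC$. Almost every term $h_0$ of a sequence representing $h$ satisfies the finitely many conditions $h_0^{-1}g_lh_0\in g'_lZ$. Choose one such $h_0$ in $\Gamma$, and put $u=hh_0^{-1}$. Then $u$ commutes with $\Gamma$ modulo $C$. So
$$u^{-1}gu=\chi(g)g\qquad(g\in\Gamma)$$
for a homomorphism $\chi:\Gamma\to C$. Multiplication by $u$ is now an isomorphism from $V_\Omega^\chi$ to $uW_0=hW_0$. Hence $V_\Omega$ and $V_\Omega^\chi$ are related, and Lemma 5.1 shows that all the values of $\chi$ lie in $C\cap K=Z$.

But then almost every term $u_0$ of a sequence representing $u$ satisfies $u_0^{-1}g_lu_0=\chi(g_l)g_l$ for all $l$. For such a $u_0$ the element $uu_0^{-1}$ commutes with $g_1,\dots,g_b$, so it lies in $C$. Thus $u$ lies in $H_0$, and so does $h$. This contradiction establishes the claim, and with it the Proposition. ∎

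**7. Proof of Theorems 1 and 2.** The preceding sections combine as follows.

**Lemma 7.1.** *Let $\Gamma$ be finitely generated, torsion-free and nilpotent, let $R$ be a commutative Noetherian ring, and let $M$ be a uniform $R\Gamma$-module. Then there are an abelian subgroup $A$ of $\Gamma$ and a prime ideal $\mathfrak p$ of $RA$ such that*

*(a) every non-zero $R\Gamma$-submodule of $M$ contains an $RA$-submodule isomorphic to $RA/\mathfrak p$,*

*(b) $\ell_\Gamma(M)=\ell_A(RA/\mathfrak p)$.*

*Proof.* By (2.2), part (a) implies $\ell_\Gamma(M)\le\ell_A(RA/\mathfrak p)$. So in (b) we need only the opposite inequality. We use induction on the Hirsch length of $\Gamma$.

Suppose first that $M$ is not impervious; in particular $\Gamma\neq1$. Take $N$ and $E$ from Lemma 4.1, and take the pair $A,\mathfrak p$ which the induction hypothesis provides for $E$. Then (a) follows from Lemma 4.1(a), and
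$$\ell_A(RA/\mathfrak p)=\ell_N(E)\le\ell_\Gamma(M).$$

Suppose next that $M$ is impervious. We take $A=Z$, and $\mathfrak p$ maximal among the annihilators in $RZ$ of non-zero elements of $M$. This ideal is prime. The elements killed by $\mathfrak p$ form a non-zero $R\Gamma$-submodule $M'$, and by maximality $M'$ is torsion-free over the domain $D=RZ/\mathfrak p$. Every non-zero submodule meets $M'$, and (a) follows.

If some $z\ne1$ in $Z$ has image 1 in $D$, then the powers of $z$ give $\ell_Z(D)=2$, and we are done. So we may assume that $Z$ embeds in $D^*$. Take a relation (2.1) for $M$.

We first move it into $M'$. Let $M_1$ be the Noetherian module generated by $m_1,\dots,m_s$. For $a$ in $\mathfrak p$ and large $n$, the kernel and the image of $a^n$ on $M_1$ are submodules with zero intersection. The kernel is non-zero, so the image is zero. As $\mathfrak p$ is finitely generated, some power of it kills $M_1$. Let $j\ge0$ be largest such that $\mathfrak p^j$ does not kill all the $m_i$, and multiply (2.1) by an element of $\mathfrak p^j$ which does not kill them all. This element commutes with the $\gamma_i$. After omitting zero terms we have a relation, no longer than before, with all $m_i$ in $M'$.

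Let $K_0$ be the field of fractions of $D$, and $K$ its algebraic closure. Over $R\Gamma$ the module $V=K\otimes_DM'$ is a direct sum of copies of $K_0\otimes_DM'$, which is an essential extension of $M'$. So $V$ is impervious over $R\Gamma$, and therefore also over $K\Gamma$.

By the Proposition, the terms of our relation with $\gamma_i$ in $\gamma_1\Gamma Z^\omega$ already have sum zero. For these write $\gamma_i=\gamma_1c_ig_i$ with $c_i$ in $Z^\omega$ and $g_i$ in $\Gamma$. Then
$$\sum c_i(g_im_i)=0,$$
and the cosets $c_iZ$ are different. The $g_im_i$ generate a finitely generated torsion-free $D$-module, which embeds in a free one. Hence $\ell_Z(D)\le s$, as required. ∎

Now we prove Theorem 2. A finitely generated virtually nilpotent group has a torsion-free nilpotent subgroup of finite index. Passing to it changes neither $\ell_\Gamma(M)$ nor the finite generation of $M$. The injective hull of the Noetherian module $M$ is a finite direct sum of uniform modules $E_j$, each meeting $M$ non-trivially. Let $A_j,\mathfrak p_j$ be the pair given for $E_j$ by Lemma 7.1 with $R=\mathbf Z$. By part (a) the module $\mathbf ZA_j/\mathfrak p_j$ embeds in $M$. Using this and part (b) we get
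$$\ell_\Gamma(M)\le\min_j\ell_{A_j}(\mathbf ZA_j/\mathfrak p_j)=\min_j\ell_\Gamma(E_j)\le\ell_\Gamma(M),$$
which is what we want.

Next we prove Theorem 1. Clearly (a) implies (b), and (b) is equivalent to (c) by Theorem A. If (a) fails, then by Lemma 2.1 there is a relation of length at most $r$. It involves only a finitely generated submodule of $M$. Theorem 2 for this submodule gives a free abelian subgroup $A$ with $\ell_A(M)\le r$. So (b) fails too.

Finally we deduce the Corollary. Suppose that $fm=0$ for some non-zero $m$ in $M$ and some non-zero $f=\sum c_ia_i$ in $\mathbf F_pA$. As in (1.1) we get $\sum c_ia_i^{p^e}m=0$ for all $e$, and this is a relation. Conversely, if $M$ is torsion-free over $\mathbf F_pA$, then its finitely generated $\mathbf F_pA$-submodules embed in free ones. So $\ell_A(M)=\infty$, and Theorem 1 applies.

**8. Proof of Theorem 3.** Here the dual module is
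$$M=\mathbf F_2\Gamma/\mathbf F_2\Gamma(1+x+y).$$
Let $e$ be the class of 1. We make $\Gamma$ act on the rational function field $\mathbf F_2(z,x)$ by letting $x$ and $z$ act by multiplication and putting
$$(yf)(x)=(1+x)f(zx).$$
Then $1+x+y$ kills the function 1. So there is a homomorphism from $M$ to $\mathbf F_2(z,x)$ taking $e$ to 1. We check that it is injective.

Let $T$ be the span over $\mathbf F_2[z,z^{-1}]$ of the elements
$$x^ie\quad(i\in\mathbf Z),\qquad y^{-j}e\quad(j\ge1).\tag{8.1}$$
We have
$$yx^ie=z^i(x^ie+x^{i+1}e),\qquad xy^{-j}e=z^j(y^{-j}e+y^{1-j}e).$$
So $T$ is stable under $x$ and $y$. The second identity shows by induction on $j$ that $T$ is stable under $x^{-1}$. Then $y^{-1}x^ie=z^{-i}x^iy^{-1}e$ shows that it is stable under $y^{-1}$. Thus $T=M$. The images of (8.1) are the $x^i$ and the $\prod_{l=1}^j(1+z^{-l}x)^{-1}$, and their poles show that they are linearly independent over $\mathbf F_2(z)$. This proves the injectivity.

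Every abelian subgroup of $\Gamma$ lies in a group $A$ generated by $z$ and some $g=x^ay^b$, with $(a,b)\ne(0,0)$ and $b\ge0$. Suppose that $M$ has a non-zero torsion element over $\mathbf F_2A$. Its translates by the powers of $g$ span a finite-dimensional space over $\mathbf F_2(z)$. So over the algebraic closure of this field there are a rational function $f\ne0$ of $x$ and a constant $c\ne0$ with
$$x^a(1+x)(1+zx)\cdots(1+z^{b-1}x)\,f(z^bx)=c\,f(x).$$
The orders at $x=0$ give $a=0$, and then the orders at infinity give $b=0$. This is a contradiction. So by the Corollary the action is mixing of all orders.

As for the entropy, the $n^4$ elements $z^cx^ay^b$ with $0\le a,b<n$ and $0\le c<n^2$ form a Følner sequence. They take the function 1 to polynomials of degree less than $2n$ in $x$ and less than $2n^2$ in $z$. These span a space of dimension at most $4n^3$ over $\mathbf F_2$. So the configurations $\xi$ have at most $2^{4n^3}$ different restrictions to these $n^4$ elements, and the entropy is zero.

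**9. A limitation result.** We show that Theorem 1 is false for polycyclic groups, even when all the abelian subgroups act in a way that is mixing of all orders.

Let $B\cong\mathbf Z^2$ be written multiplicatively, and let $\Gamma=B\rtimes\langle t\rangle$, where $t$ acts by a hyperbolic matrix. Then $\Gamma$ acts on the set $B$, with $B$ acting by translation and $t$ by conjugation. So $\mathbf F_pB$ is a $\Gamma$-module. We take $M$ to be its augmentation ideal.

Let $A\ne1$ be an abelian subgroup. If $A$ lies in $B$, then $\mathbf F_pB$ is free over $\mathbf F_pA$. Otherwise $A$ is infinite cyclic, and a generator acts on $B$ as an affine map with hyperbolic linear part. Such a map has at most one periodic point. Forgetting the coefficient at that point, if there is one, embeds $M$ in a free $\mathbf F_pA$-module. In both cases $\ell_A(M)=\infty$. Thus (b) and (c) of Theorem 1 hold for every $r$.

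On the other hand, take $a\ne1$ in $B$, and put $m=1-a$ and $a_n=t^nat^{-n}$. Then $t^nm=1-a_n$, and so
$$m-a_nm-t^nm+at^nm=(1-a_n)(1-a)-(1-a)(1-a_n)=0.$$
The four elements $1,\ a_n,\ t^n,\ at^n$ move apart as $n\to\infty$. Indeed the quotient of the first pair is $a_n$, the quotient of the second pair is $a_{-n}$, and the remaining quotients have exponent $\pm n$ in $t$. Therefore the action is not 4-mixing.
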